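\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Res}{\operatorname{Res}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{The greatest prime factor of cyclic resultants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the greatest rational prime $P_\alpha(n)$ that lies below a
prime factor of $\alpha^n-1$, for an algebraic number $\alpha$ of
arbitrary degree. We show that $P_\alpha(n)/n$ tends to infinity unless
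$\alpha$ is zero or a root of unity. This extends Stewart's solution of
a problem of Erd\H os from degree at most two to all degrees. We also
show that $P_\alpha(n)\le x$ holds for only $O(x^{2/3})$ values of $n$,
so that $P_\alpha(n)>n^{3/2-\varepsilon}$ for almost all $n$. Both
results are unconditional. They apply to the number of points of an
abelian variety over the extensions of a finite field, and to the
homology of the cyclic branched covers of a knot.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be a nonzero algebraic number that is not a root of unity.
For $n\ge1$ let $P_\alpha(n)$ be the greatest rational prime lying below
a prime ideal $\fp$ of $\Q(\alpha)$ with $v_\fp(\alpha^n-1)>0$, and put
$P_\alpha(n)=1$ if there is no such ideal. If $\alpha$ is a root of a
polynomial $f$ in $\Z[t]$, then $f$ and $t^n-1$ have a common root
modulo such a $\fp$. Hence $P_\alpha(n)$ divides the \emph{cyclic
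resultant}
\[
R_n(f)=\Res(f,t^n-1)\;.
\]
The factorization of these integers was first studied by Pierce
\cite{Pie} and Lehmer \cite{Leh}. Our aim is to bound $P_\alpha(n)$ from
below.

For $\alpha=2$ we are asking for the greatest prime factor of $2^n-1$,
and Erd\H os \cite{Erd} conjectured that $P_2(n)/n$ tends to infinity.
Stewart \cite{Ste} proved this in the form
\begin{equation}\label{stewart}
P_\alpha(n)>n\exp\Bigl(\frac{\log n}{104\log\log n}\Bigr)
\qquad\text{for $n$ large.}
\end{equation}
His result covers the Lucas and Lehmer numbers, for which $\alpha$ is
rational or quadratic of norm~$1$. It was made explicit in \cite{BGH}.
With a different constant it was extended to all quadratic $\alpha$ by
Hong \cite{Hon}, and the orders of elliptic curves over finite fields
were treated by Bilu, Hong and Luca \cite{BHL}.

In higher degree a new difficulty appears. Schinzel \cite{Sch} showed
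that for large $n$ there is a prime ideal modulo which $\alpha$ has
order $n$. Its norm exceeds $n$, but the rational prime below it may be
much smaller, and one obtains only $P_\alpha(n)>n^{1/\deg\alpha}$. We
know of no better bound in the literature for general $\alpha$. Our
first result answers the question of Erd\H os in every degree.

\begin{thm}\label{all-n}
Let $\alpha$ be a nonzero algebraic number that is not a root of unity.
There is a constant $c>0$, depending only on the degree of $\alpha$,
such that
\[
P_\alpha(n)>n\exp\Bigl(\frac{c\log n}{\log\log n}\Bigr)
\]
for all $n$ that are sufficiently large in terms of $\alpha$.
\end{thm}

The gain over $n$ in this bound, as in \eqref{stewart}, is smaller than
any power of $n$. Our second result gains a power outside a thin set of
indices.

\begin{thm}\label{counting}
Let $\alpha$ be as in Theorem~\ref{all-n}. There is a constant
$C(\alpha)$ such that, for all $x\ge1$,
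\[
\#\{n\ge1: P_\alpha(n)\le x\}\le C(\alpha)\,x^{2/3}\;.
\]
In particular,
\begin{enumerate}
\item if $\psi(n)$ tends to infinity, then
$P_\alpha(n)>n^{3/2}/\psi(n)$ for all $n$ outside a set of density zero;
\item if $0<\theta<3/2$, then $P_\alpha(n)>n^\theta$ for all but
$O(y^{2\theta/3})$ of the integers $n\le y$, and hence for almost all
prime numbers $n$.
\end{enumerate}
\end{thm}

\begin{corollary}\label{examples}
The conclusions of Theorems~\ref{all-n} and~\ref{counting} hold with
$P_\alpha(n)$ replaced by the greatest prime factor of $u_n$ in each of
the following cases.
\begin{enumerate}
\item $u_n=R_n(f)$, where $f\ne0$ in $\Z[t]$ has a nonzero root that is
not a root of unity, and $n$ runs through the indices with $u_n\neq0$.
\item $u_n=\#A(\F_{q^n})$, where $A$ is an abelian variety of positive
dimension over $\F_q$.
\item $u_n$ is the order of the first homology group of the $n$--fold
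cyclic cover of $S^3$ branched along a knot whose Alexander polynomial
has a nonzero root that is not a root of unity, and $n$ runs through the
indices for which this group is finite.
\end{enumerate}
\end{corollary}

\begin{remark}
In the cases where it applies, \eqref{stewart} bounds the number in
Theorem~\ref{counting} by $x^{1-o(1)}$. Murata and Pomerance \cite{MP}
deduced from the generalized Riemann hypothesis that
$P_2(n)>n^{4/3}/\log\log n$ for almost all $n$. Part (1) of
Theorem~\ref{counting} has a larger exponent, needs no hypothesis, and
holds in every degree.
\end{remark}

\begin{remark}
For rational $\alpha$, Murty and Wong \cite{MW} showed that the $abc$
conjecture implies $P_\alpha(n)>n^{2-\varepsilon}$ for all large $n$. We
do not reach the exponent $2$, and we do not obtain an exponent larger
than $1$ for every $n$.
\end{remark}

Both proofs start from one observation. If $\alpha^n-1$ is divisible by
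a high power of a prime $\fP$ above $p$, then $\alpha$ is
$\fP$--adically close to a root of unity. The Frobenius element $\sigma$
of $\fP$ raises that root of unity to the power $p$, so
$\sigma(\alpha)\equiv\alpha^p$ modulo the same high power of $\fP$.

We record this in Section~\ref{sec:prelim}, together with the size of
the primitive part of $\alpha^n-1$. In Section~\ref{sec:single} we treat
one prime at a time. If $\alpha$ and $\sigma(\alpha)$ are
multiplicatively independent, the box principle gives a strong bound for
the exponent of $\fP$. If they are dependent, we descend to a subfield
in which the residue degree is at most two, and there Stewart's method
applies. In Section~\ref{sec:det} we treat all primes up to $X$
together, by constructing one determinant that is highly divisible by
each of those with a large exponent. The estimates are combined in
Section~\ref{sec:end}.

\medskip
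{\bf Notation:}
We fix $\alpha$, and let $L$ be the Galois closure of $\Q(\alpha)$, $d$
its degree, and $w$ the number of its roots of unity. Implied constants,
the terms $o(1)$ and the word ``large'' may depend on $\alpha$. We write
$\varphi$ for Euler's function, $\nu(n)$ for the number of distinct
prime factors of $n$, and $h$ for the absolute logarithmic Weil height.
So $h(\alpha)>0$, and for $\xi$ in $L^*$ we have
\begin{equation}\label{liouville}
\sum_{\fP}\max(0,v_\fP(\xi))\log\Nm\fP\le d\,h(\xi)\;,
\end{equation}
where $\fP$ runs through the primes of $L$.

\section{Some preliminary estimates}\label{sec:prelim}

We call a prime $\fP$ of $L$ \emph{good} if the rational prime $p$ below
it is at least $5$ and unramified in $L$, and $\alpha$ is a unit at all
primes above $p$. This excludes only finitely many primes. The letter
$p$ will always denote the rational prime below $\fP$, and $\sigma_\fP$
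the Frobenius element of $\fP$ in $\operatorname{Gal}(L/\Q)$.

\begin{definition}
A good prime $\fP$ is \emph{primitive for $n$} if $\alpha$ has order $n$
modulo $\fP$. In that case we put $m(\fP)=v_\fP(\alpha^n-1)$. We also
put
\[
D_n=\sum_{\fP\text{ primitive for }n}m(\fP)\log\Nm\fP\;.
\]
\end{definition}

Every good prime is primitive for exactly one $n$. For that $n$ we have
$p\le P_\alpha(n)$. Also $n$ divides $\Nm\fP-1$, and hence $p^d-1$.

\begin{lemma}\label{frobenius}
Let $\fP$ be primitive for $n$. There is an $n$--th root of unity
$\omega$ in the completion $L_\fP$ such that
\[
\alpha\equiv\omega\quad\text{and}\quad
\sigma_\fP(\alpha)\equiv\omega^p\equiv\alpha^p\pmod{\fP^{m(\fP)}}\;.
\]
\end{lemma}

\begin{proof}
As $p$ does not divide $n$, Hensel's lemma for $t^n-1$ gives $\omega$
with the first property. The automorphism $\sigma_\fP$ extends to an
isometry of $L_\fP$. The $n$--th roots of unity $\sigma_\fP(\omega)$ and
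$\omega^p$ have the same reduction, so they are equal.
\end{proof}

The next estimate underlies Schinzel's theorem \cite{Sch}. We include
its proof.

\begin{proposition}\label{primitive-part}
We have $D_n=d\,h(\alpha)\varphi(n)+O(2^{\nu(n)}\log 2n)$. In
particular, $D_n\sim d\,h(\alpha)\varphi(n)$.
\end{proposition}

\begin{proof}
Normalize the absolute values $\|\cdot\|_v$ of $L$ so that the product
formula holds and $\|\xi\|_\fP=\Nm\fP^{-v_\fP(\xi)}$. Let $\Sigma$ be
the finite set consisting of the infinite places and the primes that are
not good. For $v$ in $\Sigma$ we have
\[
\log\|\alpha^n-1\|_v=n\log\max(1,\|\alpha\|_v)+O(\log 2n)\;.
\]
This is clear if $\|\alpha\|_v\ne1$. If $\|\alpha\|_v=1$ and $v$ is
finite, it follows by applying the $v$--adic logarithm to a fixed power
of $\alpha$ that is close to $1$. If $\|\alpha\|_v=1$ and $v$ is
infinite, it is Baker's bound $\|\alpha^n-1\|_v\ge(2n)^{-O(1)}$, see
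\cite[Theorem~3.1]{Bak}. Because $\alpha$ is a unit outside $\Sigma$,
the product formula gives
\[
\sum_{\fP\text{ good}}v_\fP(\alpha^n-1)\log\Nm\fP
=d\,h(\alpha)\,n+O(\log 2n)\;.
\]
Suppose $\fP$ is primitive for $k$. If $k$ does not divide $n$, then
$v_\fP(\alpha^n-1)=0$. If it does, then
$v_\fP(\alpha^n-1)=m(\fP)+v_p(n)$, since $p$ is odd, unramified and
prime to $k$. The terms $v_p(n)$ contribute at most $d\log n$ in total.
So $\sum_{k\mid n}D_k=d\,h(\alpha)\,n+O(\log2n)$, and we conclude by
M\"obius inversion.
\end{proof}

\section{Exponents of individual primes}\label{sec:single}

\begin{definition}
A good prime $\fP$ is \emph{special} if $\alpha$ and
$\sigma_\fP(\alpha)$ are multiplicatively dependent.
\end{definition}

We first show that the other primes contribute little to $D_n$, whatever
their residue degrees are.

\begin{lemma}\label{non-special}
Let $Y\ge n$. The primes that are not special and satisfy $p\le Y$
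contribute at most $Yn^{-1/2+o(1)}$ to $D_n$.
\end{lemma}

\begin{proof}
Let $\fP$ be primitive for $n$ and not special. There are more than $n$
pairs of integers $(a,b)$ with $0\le a,b\le\sqrt n$, so two of them give
the same value of $a+pb$ modulo $n$. Their difference is a pair
$(a,b)\ne(0,0)$ with $|a|,|b|\le\sqrt n$ and $n\mid a+pb$. By
Lemma~\ref{frobenius}, the number
$\xi=\alpha^a\sigma_\fP(\alpha)^b-1$ satisfies $v_\fP(\xi)\ge m(\fP)$.
It is nonzero because $\fP$ is not special. Therefore \eqref{liouville}
gives
\[
m(\fP)\log\Nm\fP\le d\,\bigl(2\sqrt n\,h(\alpha)+\log2\bigr)\;.
\]
On the other hand, $p$ is a solution of $t^d\equiv1$ modulo $n$, and
this congruence has at most $2d^{\nu(n)}=n^{o(1)}$ solutions. So there
are at most $(Y/n)\,n^{o(1)}$ primes $\fP$ to consider.
\end{proof}

Now let $\fP$ be special. Since $\alpha$ and $\sigma_\fP(\alpha)$ have
the same nonzero height, the two exponents in a multiplicative relation
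between them have the same absolute value. Hence
$\sigma_\fP(\alpha)\alpha^{-\epsilon}$ is a root of unity in $L$ for
some $\epsilon=\pm1$, so that
\begin{equation}\label{sign}
\sigma_\fP(\alpha^w)=\alpha^{\epsilon w}\;.
\end{equation}
If $\fP$ is primitive for $n$, then reducing this modulo $\fP$ shows
that
\begin{equation}\label{progression}
n\mid w(p-\epsilon)\;.
\end{equation}

\begin{corollary}\label{linear}
For large $n$ we have $P_\alpha(n)\ge n/w-1$.
\end{corollary}

\begin{proof}
Otherwise no prime that is primitive for $n$ is special, by
\eqref{progression}. Then Lemma~\ref{non-special} with $Y=n$ gives
$D_n\le n^{1/2+o(1)}$, contradicting Proposition~\ref{primitive-part}.
\end{proof}

The rest of this Section is needed only for Theorem~\ref{all-n}. We use
the following consequence of the main theorem of Yu \cite{Yu}. It is
obtained from the explicit version stated in \cite[Section~3]{Ste} by
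absorbing the numerical factors into $C_0^k$.

\begin{thm}[Yu]\label{yu}
For every $d$ there is a constant $C_0\ge1$ with the following property.
Let $\theta_1,\dots,\theta_k$ be multiplicatively independent and
generate a number field $K$ of degree at most $d$. Let $\zeta_0$
generate the group of roots of unity of $2$--power order in $K$, and
assume that $\zeta_0,\theta_1,\dots,\theta_k$ are independent in
$K^*/K^{*2}$. Let $\fp$ be an unramified prime of $K$ above $p\ge5$ at
which all $\theta_i$ are units, and let $g$ be the order of the group
generated by $\zeta_0,\theta_1,\dots,\theta_k$ modulo $\fp$. If
$b_1,\dots,b_k$ are nonzero integers of absolute value at most $B$, with
$B\ge3$, then
\[
v_\fp(\theta_1^{b_1}\cdots\theta_k^{b_k}-1)\le
C_0^k\,h(\theta_1)\cdots h(\theta_k)
\max\Bigl(g\Bigl(\frac k{\log p}\Bigr)^k,\;e^k\log p\Bigr)\log B\;.
\]
\end{thm}

It was Stewart's idea \cite{Ste} to exploit the factor $(k/\log p)^k$ by
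inserting many auxiliary numbers into a single logarithm. We have to
choose the field and these numbers in such a way that $g$ is $O(p)$.

\begin{proposition}\label{special}
There is a constant $c_1>0$, depending only on $d$, such that
\[
m(\fP)\le p\exp\Bigl(-\frac{c_1\log p}{\log\log p}\Bigr)
\]
for all special primes $\fP$ with $p$ large.
\end{proposition}

\begin{proof}
We may fix $\sigma=\sigma_\fP$, and with it the sign $\epsilon$ in
\eqref{sign}. Let $K$ be the fixed field of $\sigma$ if $\epsilon=1$,
and that of $\sigma^2$ if $\epsilon=-1$. It contains $\alpha^w$, and in
the second case $\sigma$ acts on it as a nontrivial involution. Let
$\fp$ be the prime of $K$ below $\fP$, and put
\[
G=\{\theta\in K^*:\ \sigma(\theta)\theta^{-\epsilon}
\text{ is a root of unity}\}\;.
\]
If $\theta$ in $G$ is a unit at $\fp$, then
$\theta^{w(p-\epsilon)}\equiv1$ modulo $\fp$. So the reductions of such
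elements generate a group of order at most $w(p+1)$.

Write $\alpha^w=\zeta\eta^{2^s}$ with $\eta$ in $K$, $\zeta$ a root of
unity in $K$, and $s\ge0$ maximal. This is possible by Northcott's
theorem. Then $\eta$ and $\zeta_0$ lie in $G$, and they are independent
in $K^*/K^{*2}$.

Let $q_2<q_3<\cdots$ be the rational primes that lie below good primes
and split completely in the Hilbert class field of $K$. By Chebotarev's
theorem $q_i\ll i^2$. The primes of $K$ above $q_i$ are principal of
norm $q_i$. By Dirichlet's unit theorem one of them has a generator
$\pi_i$ with $h(\pi_i)\le\log q_i+O(1)$. For $i\ge2$ put
\[
\theta_i=\pi_i\quad\text{if }\epsilon=1\;,\qquad
\theta_i=\pi_i/\sigma(\pi_i)\quad\text{if }\epsilon=-1\;.
\]
Then $\theta_i$ is in $G$. As $q_i$ splits completely in $K$, the
valuation of $\theta_i$ is $1$ at $(\pi_i)$ and is not positive at any
other prime, and this forces $\Q(\theta_i)=K$. The numbers $\eta$ and
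$\theta_j$ for $j\ge2$, $j\ne i$, are units at $(\pi_i)$.

Now take
\[
k=\Bigl\lfloor\frac{\log p}{5eC_0\log\log p}\Bigr\rfloor
\qquad\text{and}\qquad
\theta_1=\frac{\eta}{\theta_2\cdots\theta_k}\;.
\]
The valuations at the $(\pi_i)$ show that $\theta_1,\dots,\theta_k$
satisfy both independence conditions of Theorem~\ref{yu}. For large $p$
they are units at $\fp$ because $q_k<p$, and we have $h(\theta_1)\le k^2$
and $h(\theta_i)\le5\log k$ for $2\le i\le k$.

Let $\fP$ be primitive for $n$, and put $b=2^swn$. By
\eqref{progression} we have $b\le p^2$ for large $p$. Since
$\alpha^{w^2n}=\eta^b=\theta_1^b\cdots\theta_k^b$ and $p$ is unramified,
Theorem~\ref{yu} yields
\[
m(\fP)\le v_\fp(\eta^b-1)\le 2k^2\log p\cdot
\max\Bigl(2wp\Bigl(\frac{5C_0k\log k}{\log p}\Bigr)^k,\;
(5eC_0\log k)^k\log p\Bigr)\;.
\]
By the choice of $k$, the first term in the maximum is at most
$2wpe^{-k}$ and the second is $p^{o(1)}$. So $m(\fP)\le pe^{-k/2}$ for
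large $p$, which proves the Proposition.
\end{proof}

\section{The interpolation determinant}\label{sec:det}

In this Section we prove the following estimate, which saves a power of
the exponent on average over the primes. For integers $X$ and $M$ put
\[
\Theta(X,M)=\sum_{\substack{\fP\text{ good},\ p\le X\\ m(\fP)\ge M}}
\log\Nm\fP\;.
\]

\begin{proposition}\label{average}
Uniformly for $X\ge16$ and $1\le M\le X$ we have
\[
\Theta(X,M)\ll X\sqrt{\frac{\log X}{M}}\;.
\]
\end{proposition}

Let us describe the construction informally first. Fix $\sigma$ in
$\operatorname{Gal}(L/\Q)$ and put $\beta=\sigma(\alpha)$. In the plane
with coordinates $(u,z)$ consider the two sequences of points
\[
(t,\alpha^t)\quad\text{and}\quad(t,\alpha^t\beta)\;,\qquad
t=0,1,2,\dots\;.
\]
If $\sigma_\fP=\sigma$ and $m(\fP)\ge M$, then the points
$(t+p,\alpha^{t+p})$ and $(t,\alpha^t\beta)$ differ by $p$ in the first
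coordinate and agree modulo $\fP^M$ in the second. So the first $M$
derivatives of a polynomial with respect to $u$ at one of these points
determine those at the other to high precision. The points themselves do
not depend on $\fP$; only the way in which they are paired does. Hence a
single determinant formed from these derivatives is highly divisible by
all such $\fP$.

Determinants of this type were introduced into transcendence theory by
Laurent (see \cite{Lau}). The idea of accumulating Frobenius congruences
over many primes goes back at least to Dobrowolski \cite{Dob}. To see
that our determinant can be chosen nonzero we use the classical device
of a Casorati determinant.

\begin{lemma}\label{zero}
Let $M$, $N$, $S$ and $T$ be positive integers with $S\ge2$ and
$ST\le2M(N-S)$. Let $F(u,z)$ in $L[u,z]$ have degree less than $T$ in
$u$ and less than $S$ in $z$. Suppose that $F(u,\alpha^t\beta^b)$ is
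divisible by $(u-t)^M$ for all $0\le t<N$ and $b=0,1$. Then $F=0$.
\end{lemma}

\begin{proof}
Suppose not, and write $F=\sum_{l=1}^rF_l(u)z^{s_l}$ with distinct $s_l$
and nonzero $F_l$, so that $1\le r\le S$. Consider the square matrix
\[
A(u)=\bigl(F_l(u+k)\,\alpha^{ks_l}\bigr)_{0\le k<r,\ 1\le l\le r}\;.
\]
The coefficient of $\det A(u)$ in degree $\sum_l\deg F_l$ is the product
of the leading coefficients of the $F_l$ and the Vandermonde determinant
of the $\alpha^{s_l}$. As $\alpha$ is not a root of unity, $\det A(u)$
is a nonzero polynomial, of degree less than $rT$.

Let $0\le t<N-S$, and for $b=0,1$ let $y_b$ be the column vector with
entries $(\alpha^t\beta^b)^{s_l}$. The $k$--th entry of $A(u)y_b$ is
$F(u+k,\alpha^{t+k}\beta^b)$, which is divisible by $(u-t)^M$. Because
$\beta$ is not a root of unity, $y_0$ and $y_1$ span a space of
dimension $r'=\min(r,2)$. Extending a basis of this space to one of
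$L^r$, we see that $(u-t)^{r'M}$ divides $\det A(u)$. Therefore
$r'M(N-S)<rT$. Since $r/r'\le S/2$, this gives $2M(N-S)<ST$, contrary to
our assumption.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{average}]
It suffices to bound the part $\Theta_\sigma$ of $\Theta(X,M)$ that
comes from the primes with $\sigma_\fP=\sigma$. Put
\[
N=10X\;,\qquad S=\bigl\lceil\sqrt{M\log X}\,\bigr\rceil\;,\qquad
T=\Bigl\lfloor\frac{2M(N-S)}{S}\Bigr\rfloor\;.
\]
Then $2\le S\le X$ and $T\ge1$. Let $E$ be the matrix whose rows are
indexed by the triples $(t,b,j)$ with $0\le t<N$, $b=0,1$ and
$0\le j<M$, whose columns are indexed by the pairs $(i,s)$ with
$0\le i<T$ and $0\le s<S$, and whose entries are
\[
\frac1{j!}\frac{\partial^j}{\partial u^j}(u^iz^s)
\Big|_{(u,z)=(t,\alpha^t\beta^b)}
=\binom ij t^{i-j}(\alpha^t\beta^b)^s\;.
\]
(The entry is zero if $j>i$.) It has $2MN$ rows and $R=ST$ columns, and
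\begin{equation}\label{excess}
0\le 2MN-R<2MS+S\le3MS\;.
\end{equation}
By Lemma~\ref{zero} the columns are linearly independent, so $E$ has a
nonzero minor $\Delta$ of size $R$.

We first bound the height of $\Delta$. At a place $v$ of $L$, with
$|\cdot|_v$ extending the usual absolute value on $\Q$, every entry has
absolute value at most
\[
c_v\max(1,|\alpha|_v)^{NS}\max(1,|\beta|_v)^S\;,
\]
where $c_v=(2N)^T$ if $v$ is infinite and $c_v=1$ otherwise. As
$h(\beta)=h(\alpha)$, $R\le20MX$ and $T\le20MX/S$, we find
\begin{equation}\label{upper}
\begin{split}
h(\Delta)&\le R\bigl(\log R+T\log2N+(N+1)S\,h(\alpha)\bigr)\\
&\ll M^2X^2\Bigl(\frac{\log X}{S}+\frac SM\Bigr)
\ll M^2X^2\sqrt{\frac{\log X}M}\;.
\end{split}
\end{equation}

Next let $\fP$ be one of the primes occurring in $\Theta_\sigma$. The
entries of $E$ are integral at $\fP$, and $\alpha^p\equiv\beta$ modulo
$\fP^M$ by Lemma~\ref{frobenius}. Write $E(t,b,j)$ for the rows of $E$.
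From Taylor's formula
\[
\binom ij(t+p)^{i-j}
=\sum_{k\ge0}\binom{j+k}{j}p^k\binom{i}{j+k}t^{i-j-k}
\]
we obtain, for $0\le t<N-p$ and $0\le j<M$,
\begin{equation}\label{rows}
E(t+p,0,j)-\sum_{k=0}^{M-1-j}\binom{j+k}{j}p^k\,E(t,1,j+k)
\equiv0\pmod{\fP^{M-j}}\;.
\end{equation}
Let $E'$ be the matrix obtained by replacing each of these rows
$E(t+p,0,j)$ with the left hand side of \eqref{rows}. We have only
subtracted integral multiples of rows with $b=1$ from rows with $b=0$,
so $E=UE'$ for a square matrix $U$ with entries in $\Z$. By the
Cauchy--Binet formula, $\Delta$ is a $\Z$--linear combination of minors
of $E'$ of size $R$.

The exponents $M-j$ in \eqref{rows} add up to $(N-p)M(M+1)/2$, and each
of them is at most $M$. By \eqref{excess}, a minor of size $R$ omits at
most $3MS$ rows. Since $p\le X$ and $S\le X$, it follows that
\begin{equation}\label{lower}
v_\fP(\Delta)\ge\tfrac92XM^2-3SM^2\ge XM^2\;.
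\end{equation}
Now \eqref{liouville} and \eqref{lower} give
$XM^2\,\Theta_\sigma\le d\,h(\Delta)$, and the Proposition follows from
\eqref{upper}.
\end{proof}

\begin{remark}
The shift used in \eqref{rows} is $p$, and not $\Nm\fP$. This is why the
residue degrees do not enter into Proposition~\ref{average}, and why the
exponent in Theorem~\ref{counting} is independent of the degree of
$\alpha$.
\end{remark}

\section{End of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{all-n}]
Let $c=c_1/3$, with $c_1$ as in Proposition~\ref{special}. As
$d\le(\deg\alpha)!$, we may take it to depend only on the degree of
$\alpha$. Write $\lambda=\log n/\log\log n$ and $Y=ne^{c\lambda}$, and
suppose that $n$ is large and $P_\alpha(n)\le Y$. Then all primes that
are primitive for $n$ satisfy $p\le Y$.

Those that are not special contribute at most $n^{1/2+o(1)}$ to $D_n$,
by Lemma~\ref{non-special}. For the special ones, \eqref{progression}
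shows that $p\ge n/w-1$ and that $p\equiv\pm1$ modulo $n/\gcd(n,w)$. So
there are $O(Y/n)$ of them, and each satisfies
$\log p/\log\log p=(1+o(1))\lambda$. By Proposition~\ref{special} their
contribution is
\[
\ll\frac Yn\cdot Ye^{-(c_1+o(1))\lambda}\log Y
=ne^{-(c+o(1))\lambda}\;.
\]
Since $\varphi(n)\gg n/\log\log n$, we find $D_n=o(\varphi(n))$. This
contradicts Proposition~\ref{primitive-part}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counting}]
Let $\mathcal N$ be the set of $n$ with $P_\alpha(n)\le x$. By
Corollary~\ref{linear} its elements are $O(x)$, so we may assume that
$x$ is a large integer. For $x^{2/3}\le Z\ll x$ put
\[
\mathcal N_Z=\{n\in\mathcal N:\ Z\le\varphi(n)<2Z\}\;,
\]
and let $\mathcal P_Z$ be the set of primes that are primitive for some
$n$ in $\mathcal N_Z$. They all satisfy $p\le x$, and each is primitive
for only one $n$. Proposition~\ref{primitive-part} therefore gives
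\begin{equation}\label{mass}
Z\cdot\#\mathcal N_Z\ll\sum_{n\in\mathcal N_Z}D_n
=\sum_{\fP\in\mathcal P_Z}m(\fP)\log\Nm\fP\;.
\end{equation}
It also shows that every term in the last sum is at most $C_1Z$, for a
constant $C_1$ that depends only on $\alpha$.

The primes with $p\le\sqrt x$ thus contribute $O(Z\sqrt x)$, which is
$O(x\sqrt Z)$ because $Z\ll x$. For the others we have
$m(\fP)\le M_0$, where $M_0=\lfloor2C_1Z/\log x\rfloor$, and $M_0\le x$
for large $x$. By Proposition~\ref{average} they contribute at most
\[
\sum_{M=1}^{M_0}\Theta(x,M)\ll x\sqrt{\log x}\,\sum_{M=1}^{M_0}M^{-1/2}
\ll x\sqrt{M_0\log x}\ll x\sqrt Z\;.
\]
Hence \eqref{mass} gives $\#\mathcal N_Z\ll x/\sqrt Z$. Summing over
$Z=2^ix^{2/3}$ with $i\ge0$, we find that $\mathcal N$ has $O(x^{2/3})$
elements with $\varphi(n)\ge x^{2/3}$. The number of all positive
integers with $\varphi(n)\le y$ is $O(y)$ (see \cite{Bat}), so there are
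$O(x^{2/3})$ remaining elements. This proves the main assertion.

For (1), let $\psi_y$ be the infimum of $\psi(n)$ over $n\ge\sqrt y$.
Taking $x=\max(1,y^{3/2}/\psi_y)$, we see that the number of exceptions
up to $y$ is $O(\sqrt y+y\psi_y^{-2/3})=o(y)$. For (2) we take
$x=y^\theta$, and note that $y^{2\theta/3}=o(y/\log y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
In case (1), let $\alpha$ be a nonzero root of $f$ that is not a root of
unity. We saw in the Introduction that $P_\alpha(n)$ divides $R_n(f)$,
so the greatest prime factor of $R_n(f)$ is at least $P_\alpha(n)$.

The other two cases are instances of the first. In case (2) we have
$u_n=|R_n(f)|$ with $f$ the characteristic polynomial of the Frobenius
endomorphism of $A$, whose roots have absolute value $\sqrt q$. In case
(3) we have $u_n=|R_n(f)|$ with $f$ the Alexander polynomial, by Fox's
formula \cite{Fox} and the fact that $f(1)=\pm1$.
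\end{proof}

\end{document}
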